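# Fully Dynamic Bounded Min-Cuts with Polynomial Dependence on the Cut Size

Claude

*Autonomous unpublished manuscript*

## Abstract

The dynamic $k$-bounded Min-Cut problem asks to maintain an undirected graph under edge insertions and deletions so that, for any query pair $s,t$, one can report the minimum $s$-$t$ cut value if it is less than $k$. The case $k=1$ is dynamic connectivity. Jin and Sun [FOCS 2021] achieved $n^{o(1)}$ time per operation for $k=(\log n)^{o(1)}$. To our knowledge, no subpolynomial bound was known even for $k=\log n$.

We show that a polynomial dependence on $k$ suffices:

- A randomized algorithm for *edge connectivity* with amortized time $k^{O(1)}n^{o(1)}$ per operation. It also handles *vertex connectivity* in graphs of maximum degree $\Delta$, in time $(k\Delta)^{O(1)}n^{o(1)}$.
- A deterministic algorithm with the same bounds. Both algorithms can also report a minimum cut.
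- A deterministic algorithm that maintains a *global* minimum cut, whenever its value is less than $k$, in amortized time $k^{O(1)}n^{o(1)}$.

We build on two tools that Abboud et al. [ICALP 2019] used for bounded min-cuts in static digraphs: extremal cuts and network coding. We show that the relevant earliest cuts inside a cluster of an expander hierarchy all lie in one small region, which can be found locally. We then store their values implicitly, as ranks in a small matrix.

## 1 Introduction

How well two vertices are connected is among the first questions one asks about a changing network. Let $G=(V,E)$ be an undirected graph on $n$ vertices that undergoes edge insertions and deletions. Let $\lambda(s,t)$ denote the minimum $s$-$t$ cut value, which by Menger's theorem is also the maximum number of disjoint $s$-$t$ paths. We study the *$k$-bounded* problem, in which a query names any two vertices $s,t$ and asks for $\min\{k,\lambda(s,t)\}$. Cuts may consist of edges (edge connectivity) or of vertices (vertex connectivity).

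The benchmark is dynamic connectivity, the case $k=1$. It can be solved in polylogarithmic amortized time, and so can the case $k=2$ [HLT01]. For $k=3$ the best bound was for a long time $O(n^{2/3})$ [EGIN97]. For general $k$ one can maintain a sparse certificate and run a flow algorithm on it, at a cost of about $n\cdot\mathrm{poly}(k)$ per operation.

Jin and Sun [JS21] obtained deterministic worst-case time $n^{o(1)}$ for edge connectivity with $k=(\log n)^{o(1)}$. In the offline setting, where all operations are known in advance, Chalermsook et al. [CDK+21] obtained $k^{O(k)}\,\mathrm{polylog}(n)$ time per operation. Both algorithms enumerate small cuts, and hence depend at least exponentially on $k$. Liu [Liu23] constructed the underlying vertex sparsifiers in polynomial time for every $k$, but that construction is static and far from linear time. Can the dynamic problem be solved in time $k^{O(1)}n^{o(1)}$? To our knowledge this has remained open, even offline.

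**Related Work.** The dynamic expander hierarchy of Goranci, Räcke, Saranurak and Tan [GRST21] answers min-cut queries of any value in $n^{o(1)}$ time, but only up to an $n^{o(1)}$ factor. Dynamic matrix inversion gives exact vertex connectivity, even in digraphs, with superlinear update time [San07].

For the *global* minimum cut, Thorup [Tho07] achieved $\tilde O(\sqrt n)$ time when its value is polylogarithmic. Subpolynomial time is known for values up to $(\log n)^{o(1)}$ [JST24], and more recently up to $2^{\log^{3/4-\delta}n}$ for fixed $\delta>0$ [EHL26]. These algorithms do not answer pairwise queries.

### 1.1 Our Contribution

We answer the above question affirmatively (see Table 1). To treat edge and vertex cuts together, we give each vertex a capacity of $1$ or $\infty$, and assume that vertices of capacity $1$ always have degree at most $\Delta$. For edge connectivity all capacities are infinite and $\Delta=1$, so degrees are unrestricted.

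**New Algorithms.** Our main result is the following.

**Theorem 1.1.** *For every $k$ there is a randomized data structure that maintains an initially empty $n$-vertex graph under edge insertions and deletions, and returns $\min\{k,\lambda(s,t)\}$ for any query $s,t$. The amortized update time and the worst-case query time are*
$$(k\Delta)^{O(1)}\cdot 2^{O(\log^{5/6}n)},$$
*and initialization costs as much as $n$ updates. With high probability all answers in a sequence of $\mathrm{poly}(n)$ operations are correct, even if operations depend on earlier answers.*

Thus the range in which edge connectivity is as easy as connectivity, up to $n^{o(1)}$ factors, grows from $k=(\log n)^{o(1)}$ to all $k=n^{o(1)}$. Using the recent deterministic cut-covering lemma of Koana and Kumabe [KK26], we can also remove the randomness.

**Theorem 1.2.** *The bounds of Theorem 1.1 can be achieved deterministically. Both data structures can report a minimum $s$-$t$ cut whenever $\lambda(s,t)<k$, within the same query time.*

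**Corollary 1.3.** *The minimum of $k$ and the global edge connectivity of a fully dynamic graph, together with a minimum cut if its value is less than $k$, can be maintained deterministically in amortized time $k^{O(1)}2^{O(\log^{5/6}n)}$, after an initialization that costs as much as $n$ updates.*

Our update time is amortized, whereas that of [JS21] is worst-case. The exponent of $k$ is a large constant that we do not optimize. Vertex connectivity in graphs of large degree remains open.

| Time per operation | Cuts | Range | Reference |
|---|---|---|---|
| $\mathrm{polylog}(n)$ | $s$-$t$, edge or vertex | $k\le2$ | [HLT01] |
| $O(n^{2/3})$ | $s$-$t$, edge or vertex | $k=3$ | [EGIN97] |
| $k^{O(k)}\mathrm{polylog}(n)$, offline | $s$-$t$, edge | all $k$ | [CDK+21] |
| $n^{o(1)}$ | $s$-$t$, edge | $k=(\log n)^{o(1)}$ | [JS21] |
| $k^{O(1)}n^{o(1)}$ | $s$-$t$, edge | all $k$ | Theorems 1.1, 1.2 |
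| $(k\Delta)^{O(1)}n^{o(1)}$ | $s$-$t$, vertex | all $k$ | Theorems 1.1, 1.2 |
| $n^{o(1)}$ | global, edge | $k\le2^{\log^{3/4-\delta}n}$ | [EHL26] |
| $k^{O(1)}n^{o(1)}$ | global, edge | all $k$ | Corollary 1.3 |

*Table 1: Known and new bounds for exact $k$-bounded min-cuts in fully dynamic undirected graphs.*

**Techniques.** Our starting point is the work of Abboud et al. [AGI+19] on bounded all-pairs min-cuts in static digraphs. They observed that divide-and-conquer cannot be based on the minimum cuts of the parts alone, and carried instead the earliest and latest cuts (the important cuts of Marx [Mar06]), of which there can be exponentially many in $k$. Separately, they adapted the network coding of Cheung, Lau and Leung [CLL13] to vertex capacities, reading cut values off as ranks. We combine the two approaches. Earliest cuts tell us where to look, and network coding records what we find without listing any cut.

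Several other ingredients have precedents. Kratsch and Wahlström [KW20] encode terminal cuts by a small matrix, and Diks and Sankowski [DS07] maintain such matrices along a separator hierarchy of a planar graph. Lemma 4.1 is the rounding argument behind the cut approximation of [GRST21]. We read it as giving an unbreakable decomposition in the sense of Cygan et al. [CLP+14]; such decompositions have been used for static connectivity oracles [PSS+22, LLP+26]. The penalized objective of Section 4 resembles those of local flow algorithms and expander trimming [OZ14, SW19].

## 2 Preliminaries

**Graphs and cuts.** The graph $G$ is simple, and each vertex has a capacity $c(v)\in\{1,\infty\}$. Vertices of capacity $1$ are called *unit vertices*. An *$s$-$t$ cut* is a set of edges and unit vertices, excluding $s$ and $t$, that meets every $s$-$t$ path. We may assume $1\le k,\Delta\le n$. We write $\partial X$ for the set of edges with exactly one end in $X$, and $e(X,Y)$ for the number of edges between $X$ and $Y$.

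**Networks.** A *network* $H$ is a loopless multigraph with vertex capacities in $\{1,\infty\}$, together with a set $P(H)$ of *ports*. A port is a half-edge with one end in $H$. Let $\delta(v)$ be the set of edges and ports at $v$.

For $A\subseteq P(H)$, an *$A$-cut* is a set of edges, ports and unit vertices that meets every path from a port in $A$ to a port in $P(H)\setminus A$. Its minimum size is denoted $\lambda_H(A)$. Clearly $\lambda_H(A)=\lambda_H(P(H)\setminus A)\le|A|$. A network with a single vertex $v$ has the cut function
$$\mu_v(B)=\min\{|B\cap\delta(v)|,\ |\delta(v)\setminus B|,\ c(v)\}.$$

For $U\subseteq V$, let $G\langle U\rangle$ be the network $G[U]$ with ports $\partial U$. During a query, $s$ and $t$ are *marked*: their capacities are set to $\infty$, and each receives $k$ extra ports. These ports belong to every $G\langle U\rangle$ that contains the vertex. We write $P(U)$ and $\lambda_U$ for the ports and the cut function of $G\langle U\rangle$.

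**Definition 2.1 (Model).** A network $H$ is a *model* of $U$ if $P(H)=P(U)$ and $\lambda_H(A)\ge\lambda_U(A)$ for all $A$, with equality whenever $\lambda_U(A)\le k$.

**Gluing.** Let $H_1,\dots,H_r$ be vertex-disjoint networks such that each port belongs to at most two of them. Their *gluing* $H$ turns each shared port into an edge and keeps the other ports as ports.

**Lemma 2.2.** *Let $Q=\bigcup_jP(H_j)$. For every $A\subseteq P(H)$,*
$$\lambda_H(A)=\min\Big\{\sum_j\lambda_{H_j}(B\cap P(H_j))\ :\ B\subseteq Q,\ B\cap P(H)=A\Big\}.$$
*Moreover, for any such $B$, a union of $(B\cap P(H_j))$-cuts, one in each $H_j$, is an $A$-cut.*

*Proof.* Along a path from $A$ to $P(H)\setminus A$, some element of $Q$ lies in $B$ while the next one does not. Between them the path stays in a single $H_j$. This proves the second claim and the inequality "$\le$".

Conversely, let $C$ be an $A$-cut, and let $S$ be the set of vertices reachable from $A$ by paths avoiding $C$. Let $B$ consist of $A$ and the shared ports with an end in $S$. Assign each shared port in $C$ that has exactly one end in $S$ to the network containing its other end. Assign each element of $C$ that is not a shared port to its own network. This gives disjoint sets $C_j\subseteq C$.

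A path in $H_j$ that starts with a port of $B$ and avoids $C_j$ has all its vertices in $S$. If it ends with a shared port, that port is in $B$. If it ends with a port of $H$, that port is in $A$, because $C$ is an $A$-cut. Hence $C_j$ is a $(B\cap P(H_j))$-cut. ∎

Viewing $H$ as the gluing of its vertices, we get
$$\lambda_H(A)=\min\Big\{\sum_v\mu_v(B)\ :\ B\subseteq E(H)\cup P(H),\ B\cap P(H)=A\Big\}.\tag{1}$$
Each $\mu_v$ is a concave function of $|B\cap\delta(v)|$, and partial minimization preserves submodularity. Therefore $\lambda_H$ is submodular.

**Order of cuts.** We describe a cut by the set $B$ of edges and ports on its source side, and call $B$ *earlier* than $B'$ if $B\subseteq B'$. If a submodular function is minimized subject to some elements being forced in or out, its minimizers are closed under intersection. Thus there is a unique *earliest* minimizer. It can be found in time polynomial in the size of the ground set, given an evaluation oracle [Sch00]: an element belongs to it exactly when forbidding that element raises the minimum.

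**Expander hierarchies.** We use the following result.

**Theorem 2.3 ([GRST21]).** *There is a deterministic algorithm that explicitly maintains, in amortized time $2^{O(\log^{5/6}n)}$ per edge update, multigraphs $G_0=G,G_1,\dots,G_h$ with $h=O(\log^{1/6}n)$ and the following properties.*

1. *$G_{i+1}$ arises from $G_i$ by partitioning its vertices into clusters, contracting each cluster, and deleting loops. The graph $G_h$ has no edges.*
2. *For every cluster $C$ of $G_i$ and every partition $(C_1,C_2)$ of $C$, one side $C'\in\{C_1,C_2\}$ satisfies*
$$\sum_{w\in C'}\deg_{G_i}(w)\le a\cdot e(C_1,C_2)\qquad\text{and}\qquad e(C',V(G_i)\setminus C)\le\sigma\cdot e(C_1,C_2),$$
*where $1\le a\le2^{O(\log^{5/6}n)}$ and $1\le\sigma\le2^{O(\log^{2/3}n)}$.*

In the terminology of [GRST21], this is an $(\alpha,\phi)$-expander hierarchy with slack $\varsigma$. This means that each cluster $C$, after adding $\lceil\alpha/\phi_C\rceil$ loops for each boundary edge, is a $(\phi_C/\varsigma)$-expander for some $\phi_C\ge\phi$. Taking $C'$ to be the side of smaller volume gives property 2 with $a=\varsigma/\phi$ and $\sigma=\varsigma/\alpha$.

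The vertices of the graphs $G_i$ are called *nodes*. They form a forest in which the parent of a node is its cluster, and whose leaves are the vertices of $G$. We identify a node $U$ with the set of leaves below it. Its adjacency list is $\partial U$, and we write $\deg(U)=|\partial U|$. Roots have degree $0$.

## 3 Overview of Our Algorithmic Approach

Call a node *narrow* if its degree is at most a threshold $b=k\Delta\cdot n^{o(1)}$. For each narrow node we maintain a summary of size $\mathrm{poly}(b)$ from which the cut function of a model can be evaluated. An update changes $n^{o(1)}$ nodes on average, and a query concerns only the ancestors of $s$ and $t$. It therefore suffices to compute the summary of a narrow node $U$ from those of its maximal narrow descendants, its *pieces*, in time $\mathrm{poly}(b)$. The difficulty is that $U$ may have polynomially many pieces in $n$.

**Localizing the earliest cuts.** By expansion, every cut of value at most $k$ in $U$ has a side that involves only $O(b)$ edges between pieces. Still, exponentially many such edges may be involved in some small cut near the ports of $U$. We therefore compute a single cut $R$ that has *all* ports of $U$ on its source side, and that pays a small penalty for the size of that side. The penalty keeps $R$ small and lets us find it locally. By uncrossing, $R$ contains every small earliest minimum cut, for all partitions of the ports at once. The pieces that $R$ does not touch can then be merged into one vertex.

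**Encoding the model.** The resulting model is assembled from $O(b^2)$ models of pieces, so written out explicitly it would grow with each level. We store only its network-coding transfer matrix, which has one row and one column per port. Cut values are ranks of submatrices, and gluing amounts to one matrix inversion.

## 4 Structure of Cuts

Let $\beta=2^{O(\log^{5/6}n)}$ be a fixed integer that is always at least $ah\sigma^h$, $h$ and $\log n$. Set $b=\beta k\Delta$. A node $U$ is *narrow* if $\deg(U)\le b$. In that case $|P(U)|\le b+2k\le3b$. Everything in this section holds with or without marked vertices.

**Lemma 4.1.** *For every node $U$ and every $S\subseteq U$, there is a set $\mathcal F$ of proper descendants of $U$ with $\sum_{w\in\mathcal F}\deg(w)\le\beta\cdot e(S,U\setminus S)$ whose union contains $S$ or contains $U\setminus S$.*

*Proof.* We color the subtree of $U$ with two colors, level by level. Leaves are colored by membership in $S$. The children of a node $C$ are partitioned by color. Let $C'$ be the side given by Theorem 2.3, taking $C'=\emptyset$ if all children have the same color. Add the nodes of $C'$ to $\mathcal F$, and give $C$ the color of the other side.

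Let $x_i$ be the number of edges of $G[U]$ that join level-$i$ nodes of different colors, so $x_0=e(S,U\setminus S)$. The level-$i$ nodes in $\mathcal F$ have total degree at most $ax_i$.

An edge counted by $x_{i+1}$ joins two different clusters of $G_i$. Either it is counted by $x_i$, or it leaves one of the sets $C'$. The number of edges of the second kind is at most $\sigma$ times the number of edges counted by $x_i$ that lie inside clusters. Hence $x_{i+1}\le\sigma x_i$, and the total degree of $\mathcal F$ is at most $ah\sigma^hx_0$.

Finally, if a leaf is colored differently from $U$, then some node on its path to $U$ is colored differently from its parent. That node is in $\mathcal F$. ∎

**Pieces and links.** Fix a narrow node $U$ that is not a leaf. Its *pieces* are its maximal narrow proper descendants. A vertex of $U$ that lies in no piece is *heavy*. It has degree greater than $b\ge\Delta$, and therefore infinite capacity.

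The ports of $U$ and of its pieces are called *links*. Let $Q$ be the set of links, and $Q_0$ the set of links with a heavy end. By walking up the forest from an end of a link, we find in $O(h)$ time its piece, or learn that it is heavy or outside $U$.

Suppose that each piece $W$ has a model $H_W$. For $B\subseteq Q$ define
$$f(B)=\sum_W\lambda_{H_W}(B\cap P(W))+|B\cap Q_0|.$$
This function is nonnegative, integer-valued and submodular. Apply Lemma 2.2 to the gluing of the networks $G\langle W\rangle$ and the heavy vertices, and use $\mu_v(B)\le|B\cap\delta(v)|$. This gives
$$f(B)\ge\lambda_U(B\cap P(U)).\tag{2}$$
For $A\subseteq P(U)$, let $B_A$ be the earliest minimizer of $f$ subject to $B\cap P(U)=A$.

**Lemma 4.2.** *If $\lambda_U(A)\le k$, then some $A'\in\{A,P(U)\setminus A\}$ satisfies $f(B_{A'})=\lambda_U(A)$ and $|B_{A'}|\le5b$.*

*Proof.* Let $B^\circ$ attain the minimum in (1) for $G\langle U\rangle$. Let $S\subseteq U$ contain the vertices $v$ for which a majority of $\delta(v)$ lies in $B^\circ$, with ties broken arbitrarily. Call an element of $\delta(v)$ *deviant at $v$* if it is in $B^\circ$ while $v\notin S$, or outside $B^\circ$ while $v\in S$.

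At a vertex of infinite capacity there are exactly $\mu_v(B^\circ)$ deviant elements. At a unit vertex there are at most $\Delta\mu_v(B^\circ)$. So there are at most $k\Delta$ in total. Every edge between $S$ and $U\setminus S$ is deviant at one of its ends, and hence $e(S,U\setminus S)\le k\Delta$.

Lemma 4.1 now gives a set $\mathcal F$ of total degree at most $b$. After complementing $A$, $B^\circ$ and $S$ if necessary, we may assume that the union of $\mathcal F$ contains $S$. Let $A'=B^\circ\cap P(U)$ and $B=B^\circ\cap Q$.

Each node of $\mathcal F$ is narrow, so it lies inside a piece. Thus no heavy vertex $v$ is in $S$, and $\mu_v(B^\circ)=|B^\circ\cap\delta(v)|$ for all of them. For each piece $W$, equation (1) gives
$$\lambda_W(B\cap P(W))\le\sum_{v\in W}\mu_v(B^\circ)\le k,$$
so $H_W$ is exact on this set. Summing up, $f(B)\le\lambda_U(A)$. By (2), equality holds and $B$ is a minimizer for $A'$. Therefore $B_{A'}\subseteq B$.

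It remains to bound $|B|$. At most $3b$ links are ports of $U$. Any other link with an end in $S$ leaves the piece containing that end, so it lies in $\partial w$ for some $w\in\mathcal F$. There are at most $b$ such links. A link of $B$ with no end in $S$ is deviant, and there are at most $k\Delta\le b$ of those. ∎

**A region containing the earliest cuts.** Let $\theta=5b+1$. For $P(U)\subseteq R\subseteq Q$ define
$$F(R)=\theta f(R)+|R|.$$
Each port of $U$ contributes to exactly one term of $f$, so $f(P(U))\le|P(U)|$. Hence the minimum of $F$ is at most $D:=3b(\theta+1)=O(b^2)$.

**Lemma 4.3.** *Every minimizer $R$ of $F$ has $|R|\le D$, and contains every set $B_A$ of size at most $5b$.*

*Proof.* The first claim holds because $|R|\le F(R)$. Suppose that $B=B_A$ has size at most $5b$ and $B\not\subseteq R$. Since $P(U)\subseteq R$, the set $B\cap R$ also meets $P(U)$ in $A$. It is strictly earlier than $B$, so $f(B\cap R)\ge f(B)+1$. Submodularity gives $f(B\cup R)\le f(R)-1$. Then $F(B\cup R)\le F(R)-\theta+5b<F(R)$, a contradiction. ∎

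The next lemma finds such a region without reading all of $Q$.

**Lemma 4.4.** *A minimizer of $F$ can be computed with $\mathrm{poly}(b)$ time and evaluations of the functions $\lambda_{H_W}$.*

*Proof.* For a set $\mathcal E$ of *explored* pieces, define $F_{\mathcal E}$ like $F$, but omit the terms of the unexplored pieces. Then $F_{\mathcal E}$ is submodular, it is nondecreasing in $\mathcal E$, and $F_{\mathcal E}\le F$. Let $R_{\mathcal E}$ be its earliest minimizer. Adding a link that is a port neither of $U$ nor of an explored piece strictly increases $F_{\mathcal E}$. So $R_{\mathcal E}$ can be computed over a ground set of at most $3b(|\mathcal E|+1)$ links.

Start with $\mathcal E=\emptyset$ and work in rounds. In each round compute $R_{\mathcal E}$. If every piece with a port in $R_{\mathcal E}$ is explored, stop. Otherwise add all these pieces to $\mathcal E$.

When we stop, $F(R_{\mathcal E})=F_{\mathcal E}(R_{\mathcal E})\le F_{\mathcal E}(R)\le F(R)$ for every feasible $R$. Thus $R_{\mathcal E}$ minimizes $F$.

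Consider two consecutive rounds, with sets $\mathcal E\subseteq\mathcal E'$. The minimum value does not decrease. If it stays the same, then $R_{\mathcal E'}$ also minimizes $F_{\mathcal E}$, and so $R_{\mathcal E}\subseteq R_{\mathcal E'}$. If moreover these two sets are equal, the algorithm stops. Hence, until the last round, the pair $(\min F_{\mathcal E},|R_{\mathcal E}|)$ increases lexicographically. Both entries are integers between $0$ and $D$. So there are $O(D^2)$ rounds, and each explores at most $2D$ new pieces. ∎

**Theorem 4.5.** *With $\mathrm{poly}(b)$ time and evaluations of the functions $\lambda_{H_W}$, one can select $O(b^2)$ pieces of $U$ whose models, glued with one new vertex $z$ of infinite capacity and $O(b^3)$ ports, form a model of $U$.*

*Proof.* Compute $R$ by Lemma 4.4, and *keep* the pieces that have a port in $R$. There are at most $2D$ of them. Let $N$ be the set of vertices of $U$ outside the kept pieces, and give $z$ the ports $P(N)$. These are easy to list. They are the ports of $U$ that belong to no kept piece, and the links outside $P(U)$ that belong to exactly one kept piece. Let $H$ be the gluing of $z$ with the models of the kept pieces.

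The network $G\langle U\rangle$ is the gluing of $G\langle N\rangle$ with the networks $G\langle W\rangle$ of the kept pieces. We have $\mu_z\ge\lambda_N$ and $\lambda_{H_W}\ge\lambda_W$. Lemma 2.2 therefore gives $\lambda_H\ge\lambda_U$.

Now let $\lambda_U(A)\le k$, and let $B=B_{A'}$ be as in Lemma 4.2. By Lemma 4.3, $B\subseteq R$. So every piece with a port in $B$ is kept, and every link of $B$ with an end in $N$ lies in $Q_0$. By Lemma 2.2,
$$\lambda_H(A)=\lambda_H(A')\le\sum_{W\text{ kept}}\lambda_{H_W}(B\cap P(W))+|B\cap Q_0|=f(B)=\lambda_U(A).\qquad∎$$

## 5 A Randomized Algorithm via Network Coding

**The network-coding approach.** We turn a network $H$ into a digraph. Each edge becomes two opposite arcs. Each port becomes an *entering* arc, which has no tail, and a *leaving* arc, which has no head. Each unit vertex is split into an in-copy and an out-copy, joined by one arc. By Menger's theorem, $\lambda_H(A)$ is the maximum number of arc-disjoint paths from the entering arcs of $A$ to the leaving arcs of $P(H)\setminus A$.

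Let $K$ be the matrix over a finite field $\mathbb F$, indexed by arcs, in which $K[x,y]$ is an independent uniformly random element if the head of $x$ is the tail of $y$, and is $0$ otherwise. The *transfer matrix* $M_H$ is the submatrix of $(I-K)^{-1}$ whose rows are the entering arcs and whose columns are the leaving arcs. We index both by ports. The next lemma is the rank characterization of [CLL13, AGI+19], with a proof included for completeness.

**Lemma 5.1.** *Suppose that the digraph has $m$ arcs. With probability at least $1-(2^{|P(H)|}+1)m/|\mathbb F|$, the matrix $I-K$ is invertible and $\operatorname{rank}M_H[A,P(H)\setminus A]=\lambda_H(A)$ for all $A\subseteq P(H)$.*

*Proof.* First regard the random entries as variables. The polynomial $\det(I-K)$ has constant term $1$. Let $X$ be a set of entering arcs and $Y$ an equally large set of leaving arcs. By Jacobi's identity, the minor of $(I-K)^{-1}$ on rows $X$ and columns $Y$ equals $\pm p_{X,Y}/\det(I-K)$, where $p_{X,Y}$ is the determinant of $I-K$ with rows $Y$ and columns $X$ deleted.

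A nonzero term of $p_{X,Y}$ consists of $|X|$ arc-disjoint walks from $X$ to $Y$, together with cycles and fixed points. Distinct terms have distinct monomials. So $p_{X,Y}\neq0$ if and only if $|X|$ arc-disjoint paths lead from $X$ to $Y$. This proves the rank formula for variables.

Substitution cannot increase a rank. It preserves all the ranks in question if $\det(I-K)$ and one polynomial $p_{X,Y}$ for each $A$ remain nonzero. These polynomials have degree at most $m$, so the Schwartz–Zippel lemma gives the bound. ∎

Each random coefficient belongs to a single vertex of $H$. A gluing thus inherits its coefficients from its parts.

**Lemma 5.2.** *Let $H$ be the gluing of $H_1,\dots,H_r$, and suppose that all their transfer matrices exist. Then $M_H$ can be computed from $M_{H_1},\dots,M_{H_r}$ by inverting one matrix of order at most $2\sum_j|P(H_j)|$.*

*Proof.* Let $\Lambda$ be the set of arcs of $H$ that come from ports of the parts. Let $J_j$ be the set of the other arcs of $H_j$, and $J=\bigcup_jJ_j$. Within $H_j$, no arc precedes an entering arc and no arc follows a leaving arc. Hence
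$$M_{H_j}=K[\mathrm{in}_j,\mathrm{out}_j]+K[\mathrm{in}_j,J_j]\,(I-K[J_j,J_j])^{-1}\,K[J_j,\mathrm{out}_j],$$
where $\mathrm{in}_j$ and $\mathrm{out}_j$ are the entering and leaving arcs of $H_j$.

Define $K^*$ on $\Lambda\times\Lambda$ by placing $M_{H_j}$ in the block $\mathrm{in}_j\times\mathrm{out}_j$ for each $j$, with zeros elsewhere. Since $K[J,J]$ is block diagonal, $I-K^*$ is the Schur complement of $I-K[J,J]$ in $I-K$. Thus $(I-K^*)^{-1}=(I-K)^{-1}[\Lambda,\Lambda]$, and this matrix contains $M_H$. ∎

**Proof of Theorem 1.1.** We maintain the hierarchy of Theorem 2.3. For each narrow node $U$ we store its ports, its list of kept pieces, and the transfer matrix of a model $H_U$. The model itself is not stored. We use the field with $2^\ell$ elements, where $\ell=3b+O(\log n)$.

*Processing a node.* If $U$ is a leaf, then $H_U=G\langle U\rangle$, and we draw its coefficients. Otherwise we apply Theorem 4.5, evaluating each $\lambda_{H_W}$ by a rank computation. We draw fresh coefficients for $z$, and obtain $M_{H_U}$ from Lemma 5.2. In both cases the time is $\mathrm{poly}(b)$.

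*Updates.* Update the hierarchy. Call a node *touched* if it is an end of the updated edge, is newly created, or gains or loses a child. Call it *dirty* if it is touched or is an ancestor of a touched node in the new forest. A node $U$ that is not dirty has the same subtree and the same network $G\langle U\rangle$ as before, so its data remain valid. We process the narrow dirty nodes in order of increasing level. If the hierarchy spent time $T$ on the update, there are $O((T+1)(h+1))$ dirty nodes. The amortized time is thus $\mathrm{poly}(b)\cdot2^{O(\log^{5/6}n)}$, as claimed.

*Queries.* If $s$ and $t$ have different roots, answer $0$. Otherwise mark $s$ and $t$. Process bottom-up, in temporary memory, the at most $2(h+1)$ narrow nodes that contain $s$ or $t$. Their root $U$ is narrow, and its only ports are the $2k$ extra ones. Let $A$ be the set of extra ports at $s$. An $A$-cut of size less than $k$ leaves a port intact at both $s$ and $t$, so it contains an $s$-$t$ cut. Conversely, every $s$-$t$ cut is an $A$-cut, and so is $A$ itself. Therefore $\lambda_U(A)=\min\{k,\lambda(s,t)\}$. This value is at most $k$, so the model is exact on $A$, and one rank computation gives the answer.

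*Error probability.* Fix any random bits of the adversary. Consider the ideal execution, in which all cut functions of models are evaluated exactly. It is deterministic, so its operations and its models do not depend on our coefficients. It creates $\mathrm{poly}(n)$ models. Each has at most $3b$ ports, and has $\mathrm{poly}(n)$ arcs because its edges are distinct edges of $G$. The coefficients within one model are independent, since its parts come from disjoint subtrees. By Lemma 5.1 and a union bound, with high probability all transfer matrices exist and all ranks are correct. In that event the real execution coincides with the ideal one. ∎

## 6 Deterministic Algorithms with Witnesses

### 6.1 Removing the Randomness

We replace transfer matrices by small explicit networks. The tool is the cut-covering lemma of Kratsch and Wahlström [KW20], as derandomized by Koana and Kumabe.

**Theorem 6.1 ([KK26]).** *Given a digraph and vertex sets $S,T$, one can compute in deterministic polynomial time a set $Z$ of $(|S|+|T|)^{O(1)}$ vertices that contains a minimum $(A,B)$-vertex cut for all $A\subseteq S$ and $B\subseteq T$. Here cuts may intersect $A$ and $B$.*

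**Lemma 6.2.** *Given a network $H$ with port set $P$, one can compute in deterministic polynomial time a network $H'$ of size $|P|^{O(1)}$ with the same ports and $\lambda_{H'}=\lambda_H$.*

*Proof.* Form a graph $L$ whose vertices are the edges, ports and unit vertices of $H$. Join each unit vertex to its edges and ports. Join two edges or ports if they share an end of infinite capacity. The $A$-cuts of $H$ are exactly the $(A,P\setminus A)$-vertex cuts of $L$. Apply Theorem 6.1 to $L$, with both orientations of each edge and with $S=T=P$.

The network $H'$ has a unit vertex for each element of $Z\cup P$, and each port is attached to its own vertex. Two vertices are joined by $|P|$ parallel edges if $L$ has a path between them whose interior avoids $Z\cup P$.

A minimum $A$-cut of $H'$ has size at most $|P|/2$, so it uses none of these edges. Any port in it can be replaced by the corresponding vertex. A subset of $Z\cup P$ is an $A$-cut of $H'$ if and only if it is an $A$-cut of $H$. Since $Z$ contains a minimum $A$-cut of $H$, the two cut functions agree. ∎

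### 6.2 Reporting the Cut

**Lemma 6.3.** *Given a narrow node $U$ and a set $A$ with $\lambda_U(A)\le k$, a minimum $A$-cut of $G\langle U\rangle$ can be computed in time $\mathrm{poly}(b)$.*

*Proof.* If $\lambda_U(A)=0$, return the empty set. If $U$ is a leaf, the problem is trivial. Otherwise consider the gluing from Theorem 4.5. By submodular minimization, find a set $B$ that attains the minimum of Lemma 2.2 for this gluing. Recurse on $(W,B\cap P(W))$ for each kept piece $W$. Return the union of the results and the smaller of $B\cap P(N)$ and $P(N)\setminus B$.

The latter set is a $(B\cap P(N))$-cut of $G\langle N\rangle$ of size $\mu_z(B)$. By Lemma 2.2, the returned set is an $A$-cut of $G\langle U\rangle$. Since $\lambda_W\le\lambda_{H_W}$, its size is at most the cut value of the gluing, which is $\lambda_U(A)$. For the same reason, the values of the calls at any one recursion depth sum to at most $k$. Hence at most $k(h+1)$ calls have a positive value, and each takes $\mathrm{poly}(b)$ time. ∎

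**Proof of Theorem 1.2.** Run the algorithm of Section 5, but store each model $H_U$ explicitly, and evaluate its cut function by maximum flow. After each application of Theorem 4.5, shrink the gluing by Lemma 6.2. All networks handled then have size $\mathrm{poly}(b)$, so processing a node still takes $\mathrm{poly}(b)$ time.

To report a cut, in either version, apply Lemma 6.3 at the root before discarding the temporary data. If $\lambda(s,t)<k$, the result contains an $s$-$t$ cut and has size $\lambda(s,t)$, so it is a minimum $s$-$t$ cut. The output is determined by the exact cut functions, so the error analysis of Section 5 is unaffected. ∎

### 6.3 Global Minimum Cuts

The following simple reduction may be folklore.

**Proof of Corollary 1.3.** For each $j\le k$ we maintain a $j$-edge-connected multigraph $G^j$ that consists of $G$ and some *virtual* edges. It is stored in the structure of Theorem 1.2 with threshold $k+1$. Initially the virtual edges are $j$ parallel copies of a path through all vertices. We subdivide these copies, so that the stored graph is simple and has $O(kn)$ vertices.

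An edge deleted from $G$ stays in $G^j$ and becomes virtual. An inserted edge is added to $G^j$, unless it is still present from an earlier deletion, in which case it becomes real again.

After each update, repeat the following step while virtual edges remain. Pick a virtual edge $uv$ and query its ends in $G^j$. If their connectivity exceeds $j$, delete the edge, which keeps $G^j$ $j$-edge-connected. Otherwise stop. In the latter case the reported cut has $j$ edges, one of which is the virtual edge $uv$. Its real edges therefore form a cut of $G$ of size less than $j$.

Thus $G$ is $j$-edge-connected exactly when no virtual edge remains in $G^j$. If $G$ has edge connectivity $\lambda<k$, the instance $j=\lambda+1$ yields a minimum cut. Each removal of a virtual edge is charged to its creation, and each update causes at most one unsuccessful step per instance. The time bound follows. ∎

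## References

[AGI+19] A. Abboud, L. Georgiadis, G. F. Italiano, R. Krauthgamer, N. Parotsidis, O. Trabelsi, P. Uznański, D. Wolleb-Graf. Faster algorithms for all-pairs bounded min-cuts. ICALP 2019.

[CDK+21] P. Chalermsook, S. Das, Y. Kook, B. Laekhanukit, Y. P. Liu, R. Peng, M. Sellke, D. Vaz. Vertex sparsification for edge connectivity. SODA 2021.

[CLL13] H. Y. Cheung, L. C. Lau, K. M. Leung. Graph connectivities, network coding, and expander graphs. SIAM J. Comput., 2013.

[CLP+14] M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Minimum bisection is fixed parameter tractable. STOC 2014.

[DS07] K. Diks, P. Sankowski. Dynamic plane transitive closure. ESA 2007.

[EGIN97] D. Eppstein, Z. Galil, G. F. Italiano, A. Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. J. ACM, 1997.

[EHL26] A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026.

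[GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.

[HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM, 2001.

[JS21] W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.

[JST24] W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.

[KK26] T. Koana, S. Kumabe. A deterministic polynomial kernel for Odd Cycle Transversal. arXiv:2609.29141, 2026.

[KW20] S. Kratsch, M. Wahlström. Representative sets and irrelevant vertices: new tools for kernelization. J. ACM, 2020.

[Liu23] Y. P. Liu. Vertex sparsification for edge connectivity in polynomial time. ITCS 2023.

[LLP+26] X. Li, Y. Long, D. Pidugu, T. Saranurak, B. Wang. Connectivity oracle under vertex failures by shortcutting unbreakable decomposition. ICALP 2026.

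[Mar06] D. Marx. Parameterized graph separation problems. Theoret. Comput. Sci., 2006.

[OZ14] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.

[PSS+22] M. Pilipczuk, N. Schirrmacher, S. Siebertz, S. Toruńczyk, A. Vigny. Algorithms and data structures for first-order logic with connectivity under vertex failures. ICALP 2022.

[San07] P. Sankowski. Faster dynamic matchings and vertex connectivity. SODA 2007.

[Sch00] A. Schrijver. A combinatorial algorithm minimizing submodular functions in strongly polynomial time. J. Combin. Theory Ser. B, 2000.

[SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.

[Tho07] M. Thorup. Fully-dynamic min-cut. Combinatorica, 2007.
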